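# Rank rigidity for piecewise Euclidean CAT(0) complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group act geometrically on a geodesically complete piecewise Euclidean CAT(0) complex of any dimension. We prove that the group contains a rank one isometry unless the complex is a Euclidean building or a product. We also prove that every such action satisfies the duality condition.

## 1. Introduction

A geodesic in a CAT(0) space has *rank one* if it bounds no flat half-plane. An isometry has rank one if it has such an axis. The Rank Rigidity Conjecture [Ba, BBu] concerns a group Γ acting geometrically on a proper, geodesically complete CAT(0) space X. It predicts that Γ contains a rank one isometry unless X is a higher rank symmetric space, a Euclidean building or a product.

The conjecture is known in the following cases.

- Hadamard manifolds: Ballmann, Burns–Spatzier and Eberlein–Heber; see [Ba, EH].
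- Piecewise smooth 2-complexes and piecewise Euclidean 3-complexes: Ballmann–Brin [BB1, BB3].
- Cube complexes: Caprace–Sageev [CS].
- Spaces without 3-flats: Stadler [St3], building on Ricks [Ri].

Stadler [St1, St2] also proved rigidity when, for some n ≥ 2, every geodesic lies in an n-flat and some periodic n-flat bounds no flat half-space. For general piecewise Euclidean complexes the conjecture was open from dimension 4 on.

Throughout, a *Euclidean complex* is a locally finite, finite-dimensional, geodesically complete, piecewise Euclidean CAT(0) complex other than a point. Its maximal cells may have different dimensions.

**Theorem A.** *Let Γ act properly and cocompactly by cellular isometries on a Euclidean complex X. Then Γ contains a rank one isometry, or X is isometric to a Euclidean building of dimension at least 2, or X is a nontrivial metric product.*

Points ξ, η ∈ ∂X are *dual* for a group G ≤ Isom(X) if g_i x → ξ and g_i⁻¹x → η for some g_i ∈ G. The *duality condition* says that the two ends of every geodesic are dual. Ballmann [Ba, p. 7] split the conjecture into three problems: define the rank, prove rigidity under the duality condition, and prove that geometric actions satisfy this condition. Ontaneda and Ricks [OR] solved the first. We solve the other two for Euclidean complexes. Together they give Theorem A.

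**Theorem B.** *In the setting of Theorem A, Γ satisfies the duality condition.*

**Theorem C.** *Let X be a Euclidean complex and let G ≤ Isom(X) satisfy the duality condition. If G contains no rank one isometry, then X is a Euclidean building of dimension at least 2 or a nontrivial product.*

By (Q4) below, Theorem B also gives the Ballmann–Buyalo Closing Lemma for these actions: if X has a rank one geodesic, then it has a Γ-periodic one. Theorem A and [Si] give the following.

**Corollary D.** *In the setting of Theorem A, suppose that one vertex link is neither a spherical join nor a spherical building. This holds, for example, if it has positive dimension and diameter greater than π. Then Γ contains a rank one isometry, so it is virtually cyclic or acylindrically hyperbolic.*

**Method.** Kato and Oguni [KO] find rank one elements of Artin groups by reading a flat half-plane in the links along its boundary. The half-plane leaves a path of length π in each link, and they show that these paths cannot be continued consistently. Link arguments of this kind go back to [BB1].

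We apply this test to all extensions of a geodesic at once. If the paths can always be continued, then the relevant factor of the link is a building (Lemma 6). Where a link is not a building, flats are therefore constrained, and this forces a splitting. The same distinction between link distance equal to π and greater than π drives the proof of Theorem B.

We also borrow Lytchak's equidistant decomposition by chains of antipodes [Ly] and the counting proof of the de Bruijn–Erdős theorem. Lemmas 9 and 10 play the role of the angle lemma of [EH].

## 2. Preliminaries

Links carry their length metrics, with distance ∞ between components. In joins and cones, distances are truncated at π. Links in a Euclidean complex are compact, geodesically complete, piecewise spherical CAT(1) spaces.

Two points are *antipodes* if their distance is at least π. A set is *symmetric* if it contains all antipodes of its points. If a and a′ are antipodes, then by geodesic completeness every b has an antipode b′ with d(a′,b′) ≤ d(a,b). Hence closures of symmetric sets are symmetric, and antipodes are equally far from any closed symmetric set.

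By the lune lemma [BB2], the geodesics between two points at distance π form a convex suspension. In particular, a point of a link has a unique antipode exactly when the link is a suspension with that point as a tip.

The projection of a flat convex set to a factor of a product is affine and induces a Euclidean seminorm. So join factors of links are again polyhedral.

We use standard CAT(0) geometry [BH] and the following results.

**(Q1)** [Ly; see also FL] A finite-dimensional geodesically complete CAT(1) space is uniquely a join of a round sphere, thick irreducible spherical buildings, and irreducible non-buildings. We call factors of the last kind *wild*. A wild space has no nonempty proper closed symmetric subset. Finite sets with at least three points count as thick buildings.

**(Q2)** [Ly, §4] Let A and B be nonempty subsets of a CAT(1) space, each containing an antipode of each of its points. Suppose d(a,b) = π/2 for all a ∈ A and b ∈ B, and every point lies on a geodesic from A to B. Then the space is A∗B. If the Tits boundary of a proper geodesically complete CAT(0) space is a join, then the space is a product [BH, II.9.24].

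**(Q3)** [CL] A Euclidean complex of dimension at least 2 whose links are all spherical buildings is isometric to a Euclidean building.

**(Q4)** [Ba, III.1.1, III.1.5, III.3.4] Let X be proper, geodesically complete and CAT(0), and let G satisfy the duality condition. Then:

- The geodesics that are recurrent modulo G form a dense G_δ set.
- If c(∞) = c′(∞), there are c_i → c, g_i ∈ G and t_i → ∞ with g_i c_i(t_i+·) → c′.
- If X has a rank one geodesic, then G has a rank one isometry.

**(Q5)** [OR, Main Theorem] Under the hypotheses of (Q4), there is an integer k such that the parallel set P(c) is isometric to ℝᵏ for a dense G_δ set of geodesics c.

## 3. An inequality for links

Let L be a compact, connected, geodesically complete, piecewise spherical CAT(1) complex of positive dimension. For z ∈ L, let val(z) be the number of isolated points of Σ_zL plus twice the number of its other components. Then val(z) ≥ 2, with equality unless z is a vertex.

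**Proposition 1.** *Let δ: L → ℝ be continuous. Suppose that δ(a)+δ(b) = 0 whenever d(a,b) = π, and that δ(a)+δ(b) ≤ 0 whenever d(a,b) > π. Then*

$$\sum_{z\in L}(\operatorname{val}(z)-2)\,\delta(z)\ \ge\ 0 .$$

*If equality holds, then δ(a)+δ(b) = 0 for all antipodes a, b.*

*Proof.* There is nothing to prove unless δ ≢ 0 and at least one of the following holds:

- (I) val(z₀) ≥ 3 for some z₀;
- (II) diam L > π.

Assume this. We show that L is essentially a bipartite graph, and then we count. A *line* means a unit speed local geodesic ℝ → L.

**Step 1: the quotient.** Put Op(a) = {b : d(a,b) = π}. Extending or truncating geodesics gives

$$d(b,\operatorname{Op}(a))=|d(a,b)-\pi|. \tag{1}$$

So if a′ ∈ Op(a), every b has some b′ ∈ Op(b) with d(a′,b′) ≤ d(a,b).

Let [a] be the closure of the set of points reached from a by an even number of Op-steps. The Hausdorff distance between [a] and [b] is at most d(a,b). Hence these sets partition L, and d(a,[b]) equals that Hausdorff distance.

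Let τ: L → Δ be the quotient map. The space Δ is compact and geodesic, and τ maps closed balls onto closed balls of the same radius. The relation Op induces an isometric involution ι of Δ. The function δ descends to Δ, and δ∘ι = −δ.

The *profile* of a line σ is τ∘σ. It satisfies τσ(t+π) = ιτσ(t), so it is determined by its restriction to any half-line. Splicing two lines that share a segment now shows that *the profile depends only on the initial direction*. Antipodal directions have mutually reversed profiles.

Geodesics in Δ do not branch. Indeed, suppose y ≠ x lies between x and z₁ and between x and z₂, with d(y,z₁) = d(y,z₂). From a point over y, take shortest paths to the other three fibres. They form two geodesics with a common segment, so z₁ = z₂.

**Step 2: Δ is an interval.** In case (I), any two directions at z₀ are joined by an even chain of antipodes. So they have the same profile, and Δ is a segment with endpoint τ(z₀).

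In case (II), take a line σ that minimizes on [0,π+ε]. Consider a class at distance r from τσ(π), and choose b in it with d(b,σ(π)) = r. Since Op(σ(0)) ⊂ [σ(π)], formula (1) gives d(σ(0),b) = π ± r.

- With the plus sign, σ|[0,π] followed by [σ(π),b] is a geodesic.
- With the minus sign, [b,σ(π)] followed by σ|[π,π+ε] is a geodesic.

Thus τ(b) = τσ(π ± r). So Δ is a union of two segments issuing from one point. As geodesics do not branch, Δ is a segment or a circle.

Still in case (II), let Ω be the set of pairs (ιτ(a),τ(b)) that lie off the diagonal of Δ² and satisfy d(a,b) > π. It is nonempty because τ is open. For such pairs, (1) gives d(a,b) − π ≥ d(ιτ(a),τ(b)). Hence Ω is a union of components of the complement of the diagonal. We have δ(y) ≤ δ(x) for (x,y) ∈ Ω, and δ is not constant. So that complement is disconnected, Δ is a segment, and Ω is exactly one of the two components.

In both cases write Δ = [0,ρ]. Since δ ≢ 0, we have ρ > 0 and ι(t) = ρ−t. Put Z = τ⁻¹(0) and Z′ = τ⁻¹(ρ). Call the points of Z∪Z′ *focal* and all other points *regular*. In case (II), orient Δ so that Ω = {x < y}. Then:

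(2) δ(0) > 0, any two points of Z are at distance less than π, and some l, l′ ∈ Z′ are at distance greater than π.

**Step 3: horizontal lines.** A direction or segment is *horizontal* if τ changes along it at unit speed for a positive time. A line is horizontal if it contains a horizontal segment.

At a regular point, every upward horizontal direction is antipodal to every downward one. By Step 1, every antipode of a downward direction is upward. If there were two downward directions, they could not be antipodal. Extending the geodesic between them to length π would then give an upward direction at distance less than π from one of them, which is impossible. So there is exactly one downward and one upward direction, and each is the unique antipode of the other.

Let [a,a₁] be horizontal of length r, and let b ∈ Op(a). Since Op(b) ⊂ [a], formula (1) gives

$$d(a_1,b)=\pi\pm r. \tag{3}$$

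So some line extending [a,a₁] passes through b at time ±π. Apply this twice and take limits. It follows that the upward directions at all points of a regular fibre have the same profile. Hence, up to shift and reversal, all horizontal lines have one profile θ, with θ(t) = t on [0,ρ].

We claim that some focal point has two antipodal horizontal directions. In case (I), take z₀.

In case (II), let z be the point at distance π from l on a geodesic from l to l′. It is a limit of regular points of each of the open sets U₊ = {d(l,·) > π} and U₋ = {d(l,·) < π}. Upward segments from these points miss Op(l) ⊂ Z, so they stay in U₊ or U₋ respectively. In the limit we get upward segments η₊ and η₋ from z. By (1),

$$d(l,\eta_\pm(r))=\pi\pm r\qquad(0\le r\le\rho). \tag{4}$$

Their directions are antipodal, which proves the claim.

After a shift by π if necessary, the claim says that θ is even. The segment of a horizontal line over [π,π+ρ], traversed backwards, goes upward from Z. Hence θ(π+ρ−t) = θ(t) for all t, and so θ(ρ+t) = ρ−θ(t). Therefore

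$$\theta(t)=\operatorname{dist}(t,2\rho\mathbb Z),\qquad \pi=m\rho\ \text{ with } m \text{ odd}.$$

**Step 4: links of focal points.** Let y ∈ Z; the case of Z′ is the same. The set N_y ⊂ Σ_yL of horizontal directions is closed, and it is symmetric by Step 3.

Near y we have τ = ρ/2 − d(·,τ⁻¹(ρ/2)). So the derivative of τ in a direction v is cos d(v,N_y). Its zero set T_y = {v : d(v,N_y) = π/2} is symmetric. Since also τ = d(·,Z), this derivative equals the distance from v to the cone over T_y.

If T_y is empty, then N_y = Σ_yL and y is isolated in Z. We then call y a *pole*. Otherwise d(v,N_y) + d(v,T_y) = π/2 for all v. By symmetry, all distances from N_y to T_y equal π/2. So Σ_yL = N_y∗T_y by (Q2).

**Step 5: horizontal lines branch only at poles.** Let y ∈ Z with T_y ≠ ∅. It suffices to show that N_y is a round sphere. If it is not, it has a factor Λ that is a thick irreducible building or is wild. A neighbourhood of y is then isometric to a neighbourhood of a point y ∈ W in a join W∗Λ, with T_y tangent to W. Fix α ∈ Λ, taking a vertex if Λ is a building.

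At a regular point q ∈ (W∗{α})∖W near y, the horizontal directions are tangent to W∗{α}. There are two cases.

- Suppose Λ is a building. A direction with a unique antipode has no component in the thick building Σ_αΛ.
- Suppose Λ is wild. The profile of a direction at y is unchanged when its Λ-component moves along an even chain of antipodes. Such chains reach a dense subset of Λ. This is clear if Λ is disconnected. If Λ is connected, the closures of the even and odd classes cover Λ by (Q1), so they meet and coincide. Thus the 1-Lipschitz retraction W∗Λ → W∗{α} preserves τ near y. It fixes the horizontal directions at q, because they are unique.

Fix v ∈ T_y. Let q_i be the point at distance ε_i → 0 from y in the direction (v+α)/√2. After rescaling by 1/ε_i, the nearest points of Z to q_i converge to v/√2. The function f = sin d(·,W) satisfies f″+f ≥ 0 along geodesics. So its derivative in the downward direction at q_i tends to −1.

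Continue this direction inside W∗{α} until it meets W at a point y_i. After rescaling, y_i also converges to v/√2. In particular y_i ≠ y and y_i → y.

The geodesic just constructed lies on a horizontal line. It can branch at y_i, because α has several antipodes in Λ. So y_i is focal, and hence y_i ∈ Z. By uniqueness in (Q1), Λ lies in N_{y_i} or in T_{y_i}. Our horizontal direction has a nonzero Λ-component, so Λ ⊂ N_{y_i}.

Put r = (π−ρ)/2, which is a multiple of ρ. Let α′ be an antipode of α. Go distance r from y in direction α to a point a, and from y_i in direction α′ to a point b_i. Then τ(a) = τ(b_i) ∈ {0,ρ}. By (1), |d(a,b_i) − π| ≥ ρ. Hence d(a,b_i) ≤ 2r for large i. This is absurd if r = 0.

If r > 0, a subsequence of the geodesics [a,b_i] converges to a geodesic of length 2r through y. So they contain points p_i → y. Apply hinge comparison at y to (a,p_i) and at y_i to (b_i,p_i). It shows that d(a,b_i) is at least the distance in W∗Λ between (cos r)y+(sin r)α and (cos r)y_i+(sin r)α′. The cosine of that distance is

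$$\cos^2 r\,\cos d(y,y_i)-\sin^2 r<\cos 2r .$$

So d(a,b_i) > 2r, a contradiction.

**Step 6: there is a pole.** By Step 4, a focal point with disconnected link is a pole. This settles case (I).

If a horizontal direction is isolated in its link, the corresponding line runs in the one-dimensional part of L up to the next focal point. That point is then a pole.

In case (II), suppose there is no pole. By (4), some horizontal line σ minimizes on [0,π+ρ]. Put a = σ(ρ/2) and b = σ(π+ρ/2). The link of b is a suspension without isolated points, so it is connected. The function d(a,·) − π takes both signs near b. So there are b_i ∈ Op(a)∖{b} with b_i → b.

By (3), d(σ(ρ),b_i) = π − ρ/2 for large i. So a geodesic from a to b_i starts along σ. By Step 5 it cannot branch off, so b_i = b, a contradiction.

**Step 7: reduction to a graph.** Let z be a pole. Each isolated direction at z starts an edge of length ρ that ends at a pole. Now let Λ be a component of Σ_zL of positive dimension, and let σ_v be a line starting in a direction v ∈ Λ.

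There is no pole on σ_v((0,π)). Otherwise, lines in nearby directions would converge to σ_v up to the first such pole. They would give other points of its fibre arbitrarily close to it.

So l(v) = σ_v(π) is well defined and continuous on Λ. It is also locally constant. To see this, fix a small ε and take v′ close to v. Extend the geodesic from l(v′) through σ_v(ε) to length π. It ends in the fibre of z and close to z, hence at z. Step 5 then gives l(v′) = l(v).

Thus l is constant, and the segments σ_v|[0,π] form a suspension of Λ. Without its two tips this suspension is open in L. Its directions at l therefore form a component of Σ_lL consisting of horizontal directions. By Step 4, l is a pole.

Poles are ρ-separated, so there are finitely many. The union of the edges and suspensions just described is open and closed, so it is L. Different pieces meet only at poles.

In each suspension keep two opposite meridians. In case (II), choose them so that l and l′ from (2) are kept. The result is a graph L₀. It is isometrically embedded, because a full meridian in a shortest path can be replaced by a kept one.

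Take the focal points of L₀ as vertices. Then L₀ is bipartite, its edges have length ρ, and its cycles have at least 2m edges. A vertex z has valence val(z). All other points of L have val = 2.

**Step 8: counting.** Let p and p′ be the numbers of vertices in Z and Z′. Each edge has one end of each kind, so

$$\sum_z(\operatorname{val}(z)-2)\,\delta(z)=2\,\delta(0)\,(p'-p).$$

Consider the non-backtracking paths ω with m edges from a vertex z_ω ∈ Z to a vertex z′_ω ∈ Z′. Let w(ω) be the product of 1/(val−1) over the interior vertices of ω. The paths with a given end vertex have total weight equal to its valence. Hence

$$p=\sum_\omega \frac{w(\omega)}{\operatorname{val}(z_\omega)},\qquad p'=\sum_\omega \frac{w(\omega)}{\operatorname{val}(z'_\omega)} .$$

Any two vertices in Z are at distance less than π. In case (II) this is (2), and otherwise it holds because diam L = π and m is odd. So every edge at z′_ω ends a geodesic from z_ω to z′_ω. By the girth bound, distinct such geodesics have distinct first edges. Thus val(z′_ω) ≤ val(z_ω), and p′ ≥ p.

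If diam L = π, we may exchange Z and Z′. So p = p′, and the proposition holds.

In case (II), let z be the neighbour of l′ on a geodesic to l. Then d(z,l) = π, and the edge from z to l′ starts no geodesic to l. So val(l) < val(z), and p′ > p. Since δ(0) > 0, the sum is strictly positive. ∎

## 4. Proof of Theorem B

Let M ⊂ ∂X be nonempty, closed and Γ-invariant. Write b_ξ for a Busemann function of ξ, and put

$$D(x,y)=\max_{\xi\in M}\,\bigl(b_\xi(x)-b_\xi(y)\bigr).$$

This function is Γ-invariant and 1-Lipschitz in each variable.

For a geodesic c, let λ_c(t) be the supremum over ξ ∈ M of the right derivative of −b_ξ∘c at t. By convexity, λ_c is non-increasing and right-continuous.

Call a segment *even* if λ_c is constant on its interior. Equivalently, there is λ with D(c(s),c(t)) = λ(t−s) for all s < t. Evenness is a local property, and it passes to limits.

**Lemma 2.** *If all segments in a maximal cell are even, then on that cell D(x,y) depends only on y−x.*

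*Proof.* In the open cell, each b_ξ is convex and has a smooth upper support function at every point. So it is differentiable.

Let D be differentiable at (x,y), and let ξ attain the maximum. Then ∇_xD = ∇b_ξ(x) and ∇_yD = −∇b_ξ(y). Evenness forces b_ξ to be affine on [x,y]. By convexity, ∇b_ξ(x) = ∇b_ξ(y). So ∇_xD + ∇_yD = 0 almost everywhere. Since D is Lipschitz, the lemma follows. ∎

**Proposition 3.** *Every geodesic segment in X is even.*

*Proof.* Let U_j be the complement of the j-skeleton and of the maximal (j+1)-cells. Then U_j is empty for large j, and U_{−1} = X. We assume that all segments in U_j are even and prove the same for U_{j−1}.

Let E be a non-maximal j-cell with link L, and let x be an interior point of E. Unit vectors at x transverse to E have the form (w,sa), where a ∈ L and (w,s) lies in the hemisphere s > 0 of Sʲ.

Let O(v) be the initial value of λ on a segment leaving x in direction v. Let I(v) be the final limit of λ on the reversed segment. If v and v′ are antipodes, then I(v) ≥ O(v′). Define

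$$\delta_x(a)=\int_{s>0}\bigl(O(w,sa)-I(w,sa)\bigr)\,s\;d(w,s).$$

For antipodes a, b ∈ L, the directions (w,sa) and (−w,sb) are antipodes. Hence

$$\delta_x(a)+\delta_x(b)\le 0. \tag{5}$$

Consider a component of L of positive dimension. The maximal cells that contribute to it have dimension at least j+2. By Lemma 2, on this component δ_x is continuous and independent of x.

If d(a,b) = π, a path of length π from a to b spans a flat half-space near x. A segment through x with directions (w,sa) and (−w,sb) is a limit of parallel segments in this half-space. Those lie in U_j, so they are even. Thus equality holds in (5).

Each (j+1)-cell E′ ⊃ E defines a vertex z_{E′} of L. The measure s dx d(w,s) is the standard measure on oriented chords of E′, whether chords are parametrized by entry or by exit. So

$$\sum_{E\subset E'}\int_E\delta_x(z_{E'})\,dx$$

is the integral, over all chords, of the drop of λ along the chord. It is nonnegative, and it vanishes exactly when all segments in E′ are even.

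For any Γ-invariant weight μ on (j+1)-cells, counting incident pairs modulo Γ gives

$$\sum_{[E']}\frac{\mu(E')}{|\Gamma_{E'}|}\sum_{E\subset E'}\int_E\delta_x(z_{E'})\,dx=\sum_{[E]}\frac1{|\Gamma_E|}\int_E\ \sum_{E'\supset E}\mu(E')\,\delta_x(z_{E'})\,dx. \tag{6}$$

We use (6) with two weights.

*First weight.* Let μ be 1 on maximal cells and 0 on the others. The left side of (6) is nonnegative. The inner sum on the right runs over the isolated points of L, and it is nonpositive:

- If L is finite, sum (5) over all pairs.
- Otherwise, (5) gives δ_x(z) ≤ −|δ_x(a)| for every isolated z and every non-isolated a.

So both sides vanish. All segments in maximal (j+1)-cells are therefore even. By Lemma 2, δ = δ_x is now independent of x on all of L, and every inner sum is zero. Together with (5), this shows that δ ≡ 0 if L is disconnected and has more than two points. If L = {a,b}, then δ(a)+δ(b) = 0.

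*Second weight.* Let μ(E′) = val(z_{E′}) − 2 on non-maximal cells and 0 on maximal ones. This number depends only on the link of E′. The left side of (6) vanishes. On the right, disconnected links contribute zero. Each connected link contributes a nonnegative amount by Proposition 1. So every contribution vanishes.

By Proposition 1 and the first weight, equality now holds in (5) for all antipodes in every L. By continuity, I(v) = O(v′) for all antipodal directions transverse to E. So segments crossing E are even near the crossing point. Segments in E are even by Lemma 2. This completes the induction. ∎

*Proof of Theorem B.* For a ray c from x to ξ, Proposition 3 gives D(x,c(t)) = h(ξ)t for some number h(ξ). This number does not depend on x, because D is Lipschitz. The function h(ξ) = D(x,c(1)) is continuous and Γ-invariant.

If h(ξ) = 1, then by compactness some Busemann function centred in M decreases at unit speed along all of c. So h(ξ) = 1 exactly when ξ ∈ M.

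Now suppose M lies in the closure of an orbit Γξ. Since h is constant on that closure, h(ξ) = 1, so ξ ∈ M. Thus every orbit closure in ∂X is minimal.

Let c be a geodesic from η to ξ. Choose γ_i ∈ Γ so that, along a subsequence, γ_i c(·−i) converges to a geodesic c′. Put ξ′ = c′(∞). Then

$$\gamma_i\xi\to\xi',\qquad \gamma_i c(0)\to\xi',\qquad \gamma_i^{-1}c(0)\to\eta .$$

So ξ′ is dual to η and lies in the orbit closure of ξ. The set of points dual to η is closed and Γ-invariant. By minimality it contains ξ. ∎

## 5. Flats seen in links

From now on, X and G satisfy the hypotheses of Theorem C. By (Q4), the integer k of (Q5) is at least 2.

### Charts

Call a geodesic c *generic* if:

- P(c) is a k-flat;
- c is recurrent modulo G in both time directions;
- the closure of its orbit under G and time shifts contains every geodesic with endpoint c(∞).

Generic geodesics are dense. The first two conditions hold on dense G_δ sets. For the third, take a countable base of the space of geodesics, and discard the boundaries of the saturations of the basic open sets. These boundaries are closed and nowhere dense. By (Q4), every remaining geodesic satisfies the third condition.

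A *chart* is an isometric embedding F: ℝᵏ → X. Its *axis* is t ↦ F(te₁). We write F(∞v) for the endpoint of the ray t ↦ F(tv). A chart is *generic* if its axis is.

Let 𝓕 be the closure of the set of generic charts. Every geodesic is the axis of a chart in 𝓕. Every chart whose axis has a k-flat as its parallel set belongs to 𝓕. So 𝓕 is invariant under G, under translations of ℝᵏ, and under orthogonal maps preserving ℝe₁.

Two charts are *matched* if F(∞e₁) = F′(∞e₁) and

$$d(F(a),F'(a'))\ge|a-a'|\qquad\text{for all } a,a'\in\mathbb R^k. \tag{7}$$

We will often use the following observation. If ξ_i → c(∞), then along a subsequence c is a limit of geodesics ending at ξ_i. To find them, take geodesics through points far back on c.

**Lemma 4.** *Let F be generic and let F′ be matched with F. Then:*

1. *d(F(a+te₁),F′(a+te₁)) → 0 as t → ∞, for every a.*
2. *The image of F′ is the parallel set of its axis.*
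3. *There are g_j ∈ G and t_j ∈ ℝ, for j ∈ ℤ, such that t_j → ±∞ and g_jF(t_je₁+·) → F′ as j → ±∞.*

*Moreover, every chart whose axis ends at F(∞e₁) becomes matched with F after a reparametrization that preserves the direction e₁.*

*Proof.* Consider the R ∈ O(k−1) for which F∘R is a limit of charts g_jF(t_je₁+·) with t_j → ∞. By recurrence they form a nonempty closed subsemigroup, hence a group. So F itself is such a limit. The same holds with t_j → −∞.

Let F″ be any chart whose axis ends at F(∞e₁). Along the forward sequence, g_jF″(t_je₁+·) subconverges to F∘R, where R is an isometry of ℝᵏ preserving the direction e₁. Distances between asymptotic rays do not increase, so F″∘R⁻¹ is matched with F. This proves the last assertion. If F″ is already matched, (7) forces R = id. This gives (1).

By the same limit argument, a line parallel to the axis of F′ comes arbitrarily close to some line F′(a+te₁). Being parallel to that line, it equals it. This gives (2).

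Let 𝒪(F) be the closure of the orbit of F under G and time shifts. By genericity and (2), F′∘R ∈ 𝒪(F) for some R ∈ O(k−1). By (1), F ∈ 𝒪(F′), so F∘R ∈ 𝒪(F). The rotations with this last property form a group. Hence F′ ∈ 𝒪(F∘R⁻¹) ⊂ 𝒪(F). Recurrence of F in both directions now gives (3). ∎

**Lemma 5.** *Let F ∈ 𝓕 and let c be a geodesic ending at F(∞e₁). Then there is F′ ∈ 𝓕, matched with F, such that c(t) = F′(a+te₁) for some a.*

*Proof.* For generic F this follows from Lemma 4. In general, approximate F by generic charts and c by geodesics asymptotic to their axes. The parameters a stay bounded by (7), so we can pass to a limit. ∎

### The link obstruction

Suppose that Σ_yX has a wild factor Λ, so that the tangent cone at y is T×C(Λ). Let F be a chart with F(0) = y. Let Q_F(a) be the squared norm of the C(Λ)-component of dF(a). This is a positive semidefinite quadratic form on ℝᵏ.

If F′(0) = y and (7) holds, then dF(a) and dF′(−a) are antipodal. So their components are antipodal and of equal norm. In particular Q_F = Q_{F′}.

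**Lemma 6.** *If F ∈ 𝓕, F(0) = y and Q_F(e₁) > 0, then Q_F has rank one.*

*Proof.* Suppose not. Choose Q_F-orthonormal vectors u, v with u a positive multiple of e₁. Each F′ ∈ 𝓕 with F′(0) = y and Q_{F′} = Q_F defines an isometrically embedded circle S: ℝ/2πℤ → Λ. Here S(t) is the Λ-component of dF′(u cos t + v sin t).

Let 𝒮 be the family of these circles. It is invariant under t ↦ t+π. Apply Lemma 5 to geodesics that share their forward ray with an axis. We obtain:

(∗) For S ∈ 𝒮 and any antipode l of S(0), there is S′ ∈ 𝒮 with S′(0) = S(0) and S′(π) = l, such that S′(t) is antipodal to S(t+π) for all t.

So the points S(0), for S ∈ 𝒮, form a symmetric set. It is dense by (Q1). Choose S with S(0) in an open maximal cell of Λ.

Call t a *branch time* of S if the link of S(t) is not a suspension with the two directions of S as tips. Branch times form a discrete set. Let J = (s₋,s₊) be the maximal interval around 0 without them.

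In (∗), the arc S|[−ε,0] followed by S′|[0,ε] is a geodesic, and likewise with S and S′ exchanged. So S′ = S on J. If s₊ ≥ π or s₋ ≤ −π, then S(0) has a unique antipode and Λ is a suspension. This is impossible, so −π < s₋ < 0 < s₊ < π.

*Claim 1. For each q ∈ Λ, the function cos min(π,d(q,S(t))) has the form A cos t + B sin t on J.*

If q is not an antipode of S(0), extend [S(0),q] to an antipode l. Otherwise put l = q. Apply (∗), and apply the lune lemma to each half of S′. This gives such a formula on each side of 0. The two derivatives at 0 agree, since 0 is not a branch time.

*Claim 2. Every circle S′(·+π), with S′ as in (∗), also has maximal interval J.*

Let σ be any local geodesic extending S|J, and let t ∈ J. By Claim 1, d(σ(t+π),S(t′)) = π − |t−t′| for t′ near t. So for small ε, the point σ(t+π+ε) lies on the unique geodesic from σ(t+π) to S(t−ε). Thus σ has no branch time in J+π. This gives one inclusion. The same argument applied to S′(·+π) gives the other.

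Now fix t ∈ (0,s₊). Let A be the set of points S(t), where S ranges over the circles in 𝒮 with maximal interval J.

Let q be an antipode of such a point S(t). By Claim 1, the geodesic from S(0) to q has length π−t and starts backwards along S. Extend it to an antipode l of S(0), and take S′ as in (∗). The extended geodesic is one half of S′, so q = S′(t−π). By Claim 2, q ∈ A. Thus A is symmetric, and hence dense.

On the other hand, every point of A is within s₊−t of the complement of the open maximal cells of Λ. For t close to s₊ this contradicts density. ∎

### Walls

If no link has a wild factor, then X is a building by (Q1) and (Q3). So assume that wild factors occur. We will show that X is a product.

**Lemma 7.** *There is a nonempty closed convex set Y ⊂ X with the following property. Near each y ∈ Y, the pair (X,Y) is isometric to (T×C(Λ), T×{0}), where Λ is a wild factor of Σ_yX.*

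*Proof.* Let n be the largest dimension of a wild factor of any link. Consider the set of pairs (y,Λ), where Λ is a wild factor of Σ_yX of dimension n.

At a point x of a small conical ball about y, the tangent cone is the product of tangent cones of the factors of T_yX. A factor in which x has nonzero component contributes only link factors of smaller dimension. If it is Euclidean or a cone over a building, it contributes no wild factor. So the n-dimensional wild factors at x are exactly those at y in which x has zero component.

The pairs lying over this ball therefore form a finite disjoint union of convex sets of the form T×{0}. This makes each component of the set of pairs a complete length space that maps to X by a local isometric embedding. By [BH, II.4.14], it embeds isometrically. Let Y be the image of one component. ∎

Call F ∈ 𝓕 *walled* if its axis meets a translate gY without being contained in it.

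The set F⁻¹(gY) is closed and convex, and near each of its points it is an affine subspace. So it is an affine subspace. By Lemma 6 it is a hyperplane transverse to e₁. Its unit normal ν with ⟨ν,e₁⟩ > 0 is the *normal* of the wall.

The convex function d(F(·),gY) vanishes on this hyperplane. It therefore depends only on ⟨·,ν⟩. If F(0) ∈ gY, its slope next to the wall is √Q_F(ν) > 0.

Since (7) determines the form Q, we have the following stability property.

(S) Let F_i, F ∈ 𝓕 with F_i(0) = F(0) ∈ gY, and let F be walled by gY. Suppose every limit of the F_i satisfies (7) with F. Then F_i is walled for large i, and its normal and slope converge to those of F.

Let 𝒩 be the closure of the set of pairs (F,ν), where F is walled with normal ν. It is nonempty and invariant under translations of ℝᵏ. Call a pair (F,ν) *special* if F is generic and is matched with a walled chart with normal ν.

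**Lemma 8.** *Every pair in 𝒩 is a limit of special pairs.*

*Proof.* It suffices to treat a walled chart F. After a time shift, F(0) = y lies on the wall. Take generic charts F_i → F. By Lemma 5 there are charts F′_i matched with F_i such that F′_i(a_i) = y. By (7), a_i → 0. Now apply (S) to F′_i(a_i+·). ∎

## 6. Proof of Theorem C

**Lemma 9.** *Let (F,ν) ∈ 𝒩. Every geodesic ending at F(∞e₁) is the axis of a chart F′ with (F′,ν) ∈ 𝒩 and F′(∞ν) = F(∞ν).*

*Proof.* By Lemma 8 and approximation, it suffices to prove the conclusion for special pairs (F,ν). By Lemma 5 and translation invariance, it suffices to show that it holds for every chart F′ matched with F.

Let F₁ be a walled chart matched with F, with normal ν. We may assume that its wall comes from Y and that F₁(0) = y ∈ Y. By Lemma 4, choose g_j and t_j with g_jF(t_je₁+·) → F₁ as j → ±∞. Put Y_j = g_j⁻¹Y and y_j = g_j⁻¹y.

Let j → +∞. By Lemma 4(1), also g_jF′(t_je₁+·) → F₁. Apply Lemma 5 with time reversed. We get charts F′_j ∈ 𝓕 such that:

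- F′_j satisfies (7) with F′;
- F′_j(−∞e₁) = F′(−∞e₁);
- F′_j(a_j) = y_j for some a_j.

By (7), a_j − t_je₁ → 0. By convexity, the axes of the F′_j converge to the axis of F′. Lemma 4(2) and (7) then give F′_j → F′.

Apply (S) to g_jF′_j(a_j+·). It shows that F′_j is walled by Y_j, with normals ν_j → ν and slopes bounded below by some κ > 0. Hence (F′,ν) ∈ 𝒩.

It also follows that d(F(0),Y_j) → ∞. Pass to a subsequence, chosen independently of F′, along which the functions d(·,Y_j) − d(F(0),Y_j) converge. The limit is a Busemann function b_ζ by [BH, II.8.22]. Taking limits along F′_j gives

$$b_\zeta(F'(a))=\varphi(\langle a,\nu\rangle),$$

where φ is convex and −1 ≤ φ′ ≤ −κ. Let −β be the limit of φ′ at +∞.

By Lemma 4, there are h_i ∈ G and s_i → ∞ with h_iF′(s_ie₁+·) → F. Let ζ′ be a limit point of h_iζ. Then

$$b_{\zeta'}(F(a))=-\beta\langle a,\nu\rangle+\text{const}.$$

In particular, b_{ζ′} is affine on the axis c of F. So ζ′ is an endpoint of c, or it lies at infinity in a flat half-plane bounded by c. In either case it lies in the boundary of P(c) = F(ℝᵏ).

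Therefore β = 1. By convexity φ′ ≡ −1, which means that F′(∞ν) = ζ. The same holds for F′ = F, so F′(∞ν) = F(∞ν). ∎

For a pair (F,ν) and a unit vector μ ⊥ ν with e₁ ∈ span(ν,μ), call

$$\Pi(s,t)=F(s\nu+t\mu)$$

an *associated plane*. The next lemma lets us rotate the axis within such a plane.

**Lemma 10.** *Let (F,ν) be special and let μ be as above. Let w ≠ ν be a unit vector in span(ν,μ) with ⟨w,ν⟩ > 0. Then (F∘R, R⁻¹ν) ∈ 𝒩 for some R ∈ O(k) with Re₁ = w.*

*Proof.* Keep Y_j and y_j from the previous proof, and put ζ± = F(±∞ν). Use that proof with F′ = F, in both time directions. Along subsequences, the normalized distance functions of Y_{±j} converge to b_{ζ±} as j → ∞.

Choose F_j ∈ 𝓕 whose axis passes through y_{−j} and y_j. These axes converge to the axis c of F. So after reparametrization F_j → F. The chart F_j is walled by both Y_{−j} and Y_j. Both normals tend to ν, because b_{ζ±}∘F = ∓⟨·,ν⟩.

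For large j, the line t ↦ F_j(tw) therefore crosses both walls. Let F*_j ∈ 𝓕 have this line as its axis. Then F*_j is also walled by both Y_{−j} and Y_j. Pass to a limit F*, whose axis is c_w(t) = F(tw).

Each function b_{ζ±}∘F* is invariant under translations along a hyperplane. It is also affine and nonconstant on the axis. So both functions are affine.

Let ℓ(t) = F(tν). The sum b_{ζ+} + b_{ζ−} is nonnegative on X and vanishes exactly on P(ℓ). On F* it is affine and vanishes on the axis, so it vanishes identically. Thus the image of F* lies in P(ℓ) ∩ P(c_w).

This intersection lies in P(c). Indeed, in P(ℓ) = ℝ×C, either c = ℓ, or c and c_w project to the same line of C.

Since P(c) = F(ℝᵏ), we get F* = F∘R with Re₁ = w. The normals of the walls of F*_j converge to R⁻¹ν, because b_{ζ+}∘F* = −⟨·,R⁻¹ν⟩. ∎

Call a set A ⊂ ∂X *saturated* if every geodesic with one end in A has its other end in A.

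**Lemma 11.** *There are a nonempty saturated set A₀ ⊂ ∂X and a point ζ at Tits angle π/2 from every point of A₀.*

*Proof.* Let 𝒫 be the closure of the set of planes associated with special pairs. It is invariant under (s,t) ↦ (s,−t). By Lemma 8, it contains the planes associated with every (F,ν) ∈ 𝒩 with ν ≠ e₁. Write ζ(Π) for the endpoint of the ray s ↦ Π(s,0).

Let Π ∈ 𝒫 and w = (cos α, sin α), with 0 < α ≤ π/2. We claim that every geodesic asymptotic to t ↦ Π(tw) has the form t ↦ Π′(tw), where Π′ ∈ 𝒫 and ζ(Π′) = ζ(Π).

If α < π/2 and Π is associated with a special pair, apply Lemma 10 and then Lemma 9. The general case, including α = π/2, follows by approximating Π, w and the given geodesic.

Fix Π ∈ 𝒫 and put ζ = ζ(Π). Let A₀ consist of the endpoints of the lines t ↦ Π′(0,t), for all Π′ ∈ 𝒫 with ζ(Π′) = ζ. Each of them has Tits angle π/2 with ζ. The claim with α = π/2 shows that A₀ is saturated. ∎

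The following lemma now completes the proof of Theorem C, and hence of Theorem A.

**Lemma 12.** *If A₀ and ζ are as in Lemma 11, then X is a nontrivial product.*

*Proof.* For a saturated set A, let A^⊥ be the set of points at Tits angle at most π/2 from all points of A. It is closed in the cone topology.

Let ξ ∈ A^⊥, a ∈ A and x ∈ X. Extend the ray from x to a to a geodesic. Both ends lie in A, so ∠_x(ξ,a) = π/2. Hence b_a is constant on every geodesic ending at ξ. The other end of such a geodesic then has Tits angle π/2 with a. So A^⊥ is saturated.

Put B = A₀^⊥ and A = B^⊥. These sets are nonempty, closed and saturated, and B = A^⊥. Their sets of directions A_x, B_x ⊂ Σ_xX are closed and symmetric.

Let c be a geodesic from η to ξ. The angle ∠_{c(t)}(ξ,A) is non-decreasing in t, and by compactness it tends to the Tits angle ∠(ξ,A). By symmetry of A_{c(t)}, it equals ∠_{c(t)}(η,A), which is non-increasing. So it is constant. The same holds for B. Therefore

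$$\angle_x(\xi,A)=\angle(\xi,A),\qquad \angle_x(\xi,B)=\angle(\xi,B)\qquad\text{for all } x,\xi. \tag{8}$$

A direction at distance at least π/2 from a symmetric set is at distance exactly π/2 from each of its points. Together with (8), this shows that

$$B_x=\{v: d(v,A_x)\ge\pi/2\},$$

and likewise with A and B exchanged. In particular, A_x is the intersection of the closed π/2-balls about the points of B_x. So A_x is π-convex.

Let v ∈ Σ_xX∖A_x, and let a be a nearest point of A_x. Then d(a,v) ≤ π/2. Extend [a,v] to length π/2, ending at a point b. This segment makes an angle of at least π/2 with A_x at a. Hinge comparison gives d(b,A_x) ≥ π/2, so b ∈ B_x.

By (8), ∠(ξ,A) + ∠(ξ,B) = π/2 for every ξ ∈ ∂X. Both distances are attained, since A and B are compact and the Tits angle is lower semicontinuous. So every point of the Tits boundary lies on a geodesic from A to B. By (Q2), the Tits boundary is A∗B and X is a product. ∎
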